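\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremn}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\newcommand\Mo[1]{\overline{M}_{0,#1}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{The cohomological rigidity of $\Mo{n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
The moduli space $\Mo{n}$ of stable $n$-pointed rational curves is a smooth rational variety that behaves in a very rigid way. Bruno and Mella proved in \cite{BM1} that, for $n\geq5$, its only automorphisms are the permutations of the markings. Hacking proved in \cite{Ha} that it has no infinitesimal deformations. These results do not say how to recognise $\Mo{n}$ among other varieties. They do not even exclude that it degenerates to a different smooth variety, as $\P^1\times\P^1$ and $\Mo{5}$ do.

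Keel gave in \cite{Ke} a presentation of the cohomology ring of $\Mo{n}$. There is one generator for each boundary divisor, there are linear relations coming from the cross-ratios, and there are quadratic relations coming from pairs of disjoint divisors. Recent work shows that the cones of divisors escape such a simple description: the effective cone is not polyhedral for $n\geq7$, \cite{Br}, and the F-conjecture on the nef cone is false, \cite{Al}. We prove here that, nevertheless, Keel's relations know the geometry of $\Mo{n}$. For $n\geq6$ every nondegenerate solution of these relations, in divisor classes of any projective manifold, comes up to a scalar from a family of stable curves.

To be precise, for a set $S$ of six markings let $p_S\in H^6(\Mo{n})$ be the class of a general fiber of the forgetful map onto $\Mo{S}$. Let $Y$ be a projective manifold of dimension $m\geq3$. We say that a homomorphism of graded $\R$-algebras
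$$\Phi:H^*(\Mo{n},\R)\to H^*(Y,\R)$$
is \emph{algebraic} if it takes $H^2$ into the space $N^1(Y)$ spanned by divisors. We say that it is \emph{nondegenerate} if for each $S$ there is $A\in N^1(Y)$ with $\Phi(p_S)\cdot A^{m-3}\neq0$. The pull-back by a morphism is nondegenerate exactly when $Y$ dominates every $\Mo{S}$. Our main result is the following.

\begin{theoremn}\label{t1}
Let $n\geq6$, let $Y$ be a projective manifold, and let $\Phi$ be an algebraic and nondegenerate homomorphism as above. Then there are a unique morphism $f:Y\to\Mo{n}$ and a unique real number $\lambda\neq0$ such that $\Phi=\lambda^jf^*$ on $H^{2j}$, for every $j$.
\end{theoremn}

No positivity and no integrality is required of $\Phi$. The proof reduces to threefolds and goes as follows. As in \cite{BM1}, the key objects are the forgetful maps onto $\Mo{4}\cong\P^1$. Their fibers give classes of square zero on $Y$. We first show that the relations among these classes force them to be nef, up to a common sign. The Hodge--Riemann relations then produce real divisors that represent the boundary classes, and these divisors assemble into fibrations onto curves. Finally we recover the cross-ratios as quotients of logarithmic $1$-forms.

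When $\Phi$ is an isomorphism we obtain a Torelli theorem.

\begin{theoremn}\label{t2}
Let $n\geq6$ and let $Y$ be a compact K\"ahler manifold. Any isomorphism of graded rings $H^*(\Mo{n},\Z)\to H^*(Y,\Z)$ that preserves the first Chern class is induced by a unique isomorphism $Y\to\Mo{n}$. If $n\geq8$ the same holds with real coefficients, and for any compact complex manifold $Y$ bimeromorphic to a K\"ahler manifold.
\end{theoremn}

In particular a K\"ahler manifold symplectomorphic to $\Mo{n}$, endowed with any K\"ahler form, is biholomorphic to it. Moreover $\Mo{n}$ is globally rigid.

\begin{theoremn}\label{t3}
Let $n\geq6$. If a smooth proper family of complex manifolds over a connected base has a fiber isomorphic to $\Mo{n}$, then every K\"ahler fiber is isomorphic to $\Mo{n}$.
\end{theoremn}

All three statements fail for $n=5$, see Remark \ref{rem:5}. Without the hypothesis on the Chern class we prove that a K\"ahler manifold $Y$ with the cohomology ring of $\Mo{n}$ is a finite cover of it, but we are not able to prove that the degree is one. Our results concern maps to $\Mo{n}$, and they leave open the conjecture of \cite{BM2} on fibrations from $\Mo{n}$.

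Theorem \ref{t1} is a relative of the Castelnuovo--de Franchis theorem, in the form given by Catanese \cite{Ca}, and of Siu's strong rigidity \cite{Si}. There the rigidity comes from the fundamental group, while here the target is simply connected. The models for Theorems \ref{t2} and \ref{t3} are the results of Hirzebruch--Kodaira \cite{HK} and Hwang--Mok \cite{HM} on homogeneous spaces of Picard number one. Several of our tools have predecessors. The passage from disjoint divisors to fibrations is due to Totaro \cite{To}, and Pereira \cite{Pe} used logarithmic forms for the same purpose. The way we read cross-ratios from forms is close to the description of $\Mo{n}$ by Gaudin subalgebras in \cite{AFV}. The idea of detecting Hodge types from the ring structure goes back to Deligne and Voisin, \cite{Vo}.

\section{Preliminaries}
We work over $\C$, manifolds are connected, and cohomology has real coefficients unless otherwise stated. A modification of a projective manifold is a birational morphism onto it from another projective manifold.

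For $I\subset\{1,\ldots,n\}$ with $2\leq|I|\leq n-2$, let $E_I=E_{I^c}$ be the corresponding boundary divisor of $\Mo{n}$. For $2\leq j\leq n/2$, let $B_j$ be the reduced union of the $E_I$ with $|I|=j$. Two sets $I$ and $J$ \emph{cross} if each of $I$, $I^c$ meets each of $J$, $J^c$. Let $\pi_S:\Mo{n}\to\Mo{S}$ be the map that retains the markings in $S$. The letter $q$ always denotes a set of four markings, and $D_q$ is the class of a fiber of $\pi_q$. We say that $I$ \emph{splits} $q$ if $|I\cap q|=2$. A \emph{cross-ratio} of $q$ is the composition of $\pi_q$ with one of the six isomorphisms $\Mo{q}\to\P^1$ that take the boundary to $\{0,1,\infty\}$. We use the following facts.

\begin{itemize}
\item[(M1)] The ring $H^*(\Mo{n},\Z)$ is torsion free and generated by the $E_I$. If $I$ and $J$ cross then $E_I\cap E_J=\emptyset$. Moreover $\pi_S^*E_J=\sum_{I\cap S=J}E_I$. The $E_I$ that split $q$ are the components of the three boundary fibers of $\pi_q$, and the other fibers are irreducible and rational, \cite{Ke}.
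\item[(M2)] The conormal bundle of $E_I\cong\Mo{|I|+1}\times\Mo{|I^c|+1}$ is the sum of the two cotangent classes at the node. It is nef and big, \cite{Ka}.
\item[(M3)] The product of all the $\pi_q$ is a closed embedding, \cite{GHP}.
\item[(M4)] On $\Mo{5}$ the five classes $D_q$ are a basis of $H^2$, and the product of any two distinct ones is a point. For $S=\{a,b,c,d,e,h\}$ we have $p_S=D_{abcd}\,D_{abce}\,D_{abch}$.
\item[(M5)] The canonical class is $K=\sum_j\big(\frac{j(n-j)}{n-1}-2\big)B_j$. The $B_j$ are linearly independent, and $\sum b_jB_j$ is pseudoeffective only if all $b_j\geq0$. An $S_n$-invariant effective divisor that is not big is supported on the boundary. For $n=6$ the class $-K$ is nef and big, \cite{KM}.
\end{itemize}

We call a real symmetric bilinear form, possibly degenerate, \emph{hyperbolic} if it has exactly one positive eigenvalue.

\begin{lemma}\label{lem:hyp}
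Consider a hyperbolic form and vectors $a,x,y$ with $a^2>0$, $x^2\geq0$ and $y^2\geq0$.
\begin{itemize}
\item[(i)] If $xa=0$ then $x$ is in the radical.
\item[(ii)] If $xy=0$ then $x$ and $y$ are linearly dependent modulo the radical.
\item[(iii)] $(xy)(xa)(ya)\geq0$.
\item[(iv)] If $xa\geq0$ and $ya\geq0$ then $2(xa)(ya)\geq(xy)\,a^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Modulo the radical the form is negative definite on $a^\perp$. Scale $a$ so that $a^2=1$. The Cauchy--Schwarz inequality on $a^\perp$ gives $|xy-(xa)(ya)|\leq|xa|\,|ya|$. The statements follow from this and from its equality case.
\end{proof}

A class in $N^1(Y)$ is \emph{movable} if it lies in the closed cone spanned by linear systems without fixed components.

\begin{definition}
Let $Y$ be a smooth projective threefold and $W\in N^1(Y)$. The \emph{$W$-form} is the bilinear form $(x,y)\mapsto x\cdot y\cdot W$ on $N^1(Y)$.
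\end{definition}

Let $W$ be a prime divisor. By the Hodge index theorem the $W$-form is hyperbolic, and its radical consists of the classes that are numerically trivial on $W$. A nonzero movable class is a limit of positive multiples of prime divisors, so its form is hyperbolic too. In both cases ample classes have positive square. If $W$ is ample the $W$-form is nondegenerate.

We also need some facts on a projective manifold $Y$ of dimension $m$, with an ample class $A$.
\begin{itemize}
\item[(V1)] A class $\alpha\in N^1(Y)$ is pseudoeffective if $\mu^*\alpha\cdot H_1\cdots H_{m-1}\geq0$ for every modification $\mu$ and all ample classes $H_i$ on it, \cite{BDPP}.
\item[(V2)] Let $\alpha$ be pseudoeffective and $Z$ a prime divisor. Let $\sigma_Z(\alpha)$ be the limit, for $\e\to0^+$, of the infimum of the multiplicities along $Z$ of the effective real divisors in the class $\alpha+\e A$. Then $N(\alpha)=\sum\sigma_Z(\alpha)Z$ is a finite sum, $P(\alpha)=\alpha-N(\alpha)$ is movable, and $\vol P(\alpha)=\vol\alpha$. If $\alpha$ is movable and $\mu$ is a modification, then $N(\mu^*\alpha)$ is $\mu$-exceptional. On a surface this is the Zariski decomposition, \cite{Na}, \cite{Bo}.
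\item[(V3)] Let $T$ be a prime divisor on a modification $\mu$, with $\sigma_T(\mu^*\alpha)=0$. Then for every $\e>0$ the class $\alpha+\e A$ contains an effective real divisor whose support does not contain $\mu(T)$, \cite{ELMNP1}, \cite[Chapter V]{Na}.
\item[(V4)] The volume is $C^1$ on the big cone. For $\alpha$ big there are modifications $\mu_k$ and nef classes $H_k$, with $\mu_k^*\alpha-H_k$ pseudoeffective, such that $H_k^m\to\vol\alpha$ and the derivative of the volume at $\alpha$ in any direction $x$ is $m\lim H_k^{m-1}\cdot\mu_k^*x$. In the direction of a prime divisor $Z$ this derivative is at most $m\vol(\alpha_{|Z})$, \cite{BFJ}.
\item[(V5)] Let $L$ be nef and big. Its augmented base locus is the intersection of the supports of the effective real divisors $F$ with $L-F$ ample. Every divisorial component $Z$ of this locus has $L^{m-1}\cdot Z=0$, \cite{ELMNP2}.
\end{itemize}

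The next Lemma is our source of divisors. For semiample $L$ it is classical, compare \cite{dCM}. For nef classes we use degenerating K\"ahler metrics, in the spirit of \cite{FX}.

\begin{lemma}\label{lem:key}
Let $Y$ be a projective manifold of dimension $m\geq3$. Let $L,x\in N^1(Y)$, with $L$ nef and big and $x\cdot L=0$ in $H^4(Y)$. Then $x$ is a linear combination of prime divisors on which $L$ is numerically trivial. The classes of such prime divisors are linearly independent.
\end{lemma}
\begin{proof}
Let $U$ be the complement of the augmented base locus of $L$. Fix a K\"ahler form $\omega$ in an ample class $A$ and a smooth closed $(1,1)$-form $\ell$ in the class $L$. Finitely many divisors $F$ as in (V5) cut out $Y\setminus U$. Each of them gives a K\"ahler current in the class $L$, smooth away from $F$. The regularized maximum of their potentials is a function $\psi$, smooth on $U$ and tending to $-\infty$ along $Y\setminus U$, with $\ell+dd^c\psi>0$ on $U$.

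Fix a compact set $V\subset U$, and let $L_\e=L+\e A$. For $\e>0$ choose a smooth function $u_\e$ with $\ell+\e\omega+dd^cu_\e>0$. After subtracting a large constant from $u_\e$, the regularized maximum of $\psi$ and $u_\e$ is smooth on $Y$ and equal to $\psi$ near $V$. It defines a K\"ahler form $\omega_\e$ in the class $L_\e$, and on $V$ these forms converge to a K\"ahler form as $\e\to0$.

Write $x=x_\e+c_\e L_\e$ with $x_\e\cdot L_\e^{m-1}=0$. Since $x\cdot L=0$, $L^m>0$ and $m\geq3$, both $c_\e$ and $x_\e^2\cdot L_\e^{m-2}$ tend to zero. By the Hodge--Riemann relations the latter is a fixed negative multiple of the squared $L^2$ norm of the $\omega_\e$-harmonic representative of $x_\e$. Hence $x$ has representatives that tend to zero in $L^2(V)$, and $x$ pairs to zero with every closed form supported in $V$. As $V$ is arbitrary, $x_{|U}=0$ by Poincar\'e duality. Therefore $x=\sum c_ZZ$, where $Z$ runs over the divisorial components of $Y\setminus U$.

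Let $\nu(Z)$ be the numerical dimension of $L_{|Z}$. By (V5) these components have $\nu(Z)\leq m-2$. For $0\leq k\leq m-2$ set
$$Q_k(y,y')=y\cdot y'\cdot L^k\cdot A^{m-2-k}.$$
A prime divisor with $\nu(Z)<k$ is in the radical of $Q_k$. Let $Z_1,\ldots,Z_r$ be distinct prime divisors with $\nu(Z_i)=k$. Write $L=A'+\sum e_jZ_j+F$, with $A'$ ample, $e_j\geq0$, and $F$ effective and containing no $Z_i$. From $Q_k(L,Z_i)=0$ we get
$$\sum_je_jQ_k(Z_j,Z_i)\leq-Q_k(A',Z_i)<0.$$
The off-diagonal entries of the matrix $Q_k(Z_i,Z_j)$ are nonnegative, so this matrix is negative definite. For $k=0$ this gives the linear independence. Now let $k$ be the largest $\nu(Z)$ with $c_Z\neq0$. Then $Q_k(x,x)<0$, and $x\cdot L=0$ forces $k=0$.
\end{proof}

We will apply this to the classes
$$L_I=\sum_{I\text{ splits }q}D_q.$$
The class $L_I$ is nef and $L_I\cdot E_I=0$. It is also big. Indeed, put a marking of $I$ at $0$ and a marking of $I^c$ at $\infty$. The ratios $x_i/x_j$ of the other coordinates, with $i\in I$ and $j\notin I$, are cross-ratios of sets split by $I$, and they determine the point of $M_{0,n}$.

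\begin{lemma}\label{lem:ann}
Let $n\geq6$ and $x\in H^2(\Mo{n})$.
\begin{itemize}
\item[(i)] If $x\cdot D_q=0$, then $x$ is a linear combination of the $E_I$ that split $q$.
\item[(ii)] If $x\cdot D_q=0$ for every $q$ split by $I$, then $x\in\R E_I$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The condition is rational, so we may assume that $x$ is a line bundle. A general fiber of $\pi_q$ is a rational manifold of dimension at least two. By the Hodge index theorem $x$ is trivial on it. Hence $x$ is a combination of components of fibers, and (M1) applies.

(ii) By Lemma \ref{lem:key}, $x$ is a combination of prime divisors $Z$ contracted by $\pi_q$ for every $q$ split by $I$. If $Z$ met $M_{0,n}$ it would be a whole fiber of all these maps, against the bigness of $L_I$. So $Z=E_J$, with $|J\cap\{a,b\}|+|J\cap\{c,d\}|=2$ for all pairs $\{a,b\}\subset I$ and $\{c,d\}\subset I^c$. We may assume $|I|\geq3$. The first summand does not depend on the pair, so it is $0$ or $2$. Thus $J$ is $I$ or $I^c$.
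\end{proof}

\section{Classes of square zero on threefolds}\label{sec:nef}
In this section $Y$ is a smooth projective threefold and $A$ is an ample class. We use the same letter for a class and its pull-back to a modification.

A class of square zero need not be nef up to sign, as a Hirzebruch surface shows. We prove that three such classes are nef as soon as their pairwise products are nonnegative on all surfaces. We start with a single class.

\begin{lemma}\label{lem:psef}
Let $D\in N^1(Y)$ satisfy $D^2=0$ and $D\cdot A^2>0$. Then $D$ is pseudoeffective, and $\vol(A+tD)\to\infty$ as $t\to\infty$.
\end{lemma}
\begin{proof}
Let $H_1,H_2$ be ample classes on a modification of $Y$. By Lemma \ref{lem:hyp}(i) for the $H_1$-form, $D\cdot H_1\cdot H_2\neq0$. So its sign does not depend on $H_1,H_2$. Letting both tend to $A$ we see that it is positive. Hence $D$ is pseudoeffective by (V1).

Let $H$ be a nef and big class on a modification. Lemma \ref{lem:hyp}(iv), with $a=H$, applied to the $H$-form and to the $A$-form gives
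$$2(DH^2)(AH^2)\geq(DAH)H^3,\qquad 2(DAH)(A^2H)\geq(DA^2)(AH^2).$$
Therefore $4(DH^2)(A^2H)\geq(DA^2)H^3$. If $A+tD-H$ is pseudoeffective then $A^2H\leq A^3+tDA^2$. By (V4) the function $v(t)=\vol(A+tD)$ satisfies
$$\frac{v'(t)}{v(t)}\geq\frac34\cdot\frac{DA^2}{A^3+tDA^2},$$
and the second statement follows by integration.
\end{proof}

\begin{lemma}\label{lem:big}
Let $P\neq0$ be a movable class and let $x$ be in the radical of the $P$-form. Let $Z\subset Y$ be a smooth prime divisor with $x^2\cdot Z>0$. Then for every $s>0$ the class $P+\e(A-sZ)$ is big for all small $\e>0$.
\end{lemma}
\begin{proof}
The class $P_{|Z}$ is pseudoeffective. Let $P_{|Z}=P'+N'$ be its Zariski decomposition. We claim that $x\cdot\Sigma=0$ for every component $\Sigma$ of $N'$.

Let $\mu$ be a modification that is the blow up of $\Sigma$ away from finitely many points, and let $T$ be the exceptional divisor that dominates $\Sigma$. If $\sigma:=\sigma_T(\mu^*P)$ were zero, the divisors given by (V3) would restrict to effective divisors on $Z$ not containing $\Sigma$. Then $\Sigma$ would not occur in $N'$. So $\sigma>0$. By (V2) the class
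$$\tilde P=\mu^*P-\sigma T-T'$$
is movable, for some real divisor $T'$ lying over finitely many points. The $\tilde P$-form agrees with the $P$-form on $N^1(Y)$. In this form $A$ has positive square, and $x$ is isotropic and orthogonal to $A$. By Lemma \ref{lem:hyp}(i), $x$ is in the radical of the $\tilde P$-form. Hence
$$0=\tilde P\cdot x\cdot T=-\sigma\,x\cdot T^2=\sigma\,x\cdot\Sigma,$$
and the claim is proved.

It follows that $x\cdot P'=x\cdot P\cdot Z=0$. Since $P'$ is nef and $x_{|Z}$ has positive square, $P'=0$. The support of $N'$ is negative definite, so there is a nef and big class $M$ on $Z$ with $M\cdot P_{|Z}=M\cdot N'=0$. Every class $\beta$ on $Z$ satisfies $\vol\beta\leq(\beta\cdot M)^2/M^2$. Thus
$$\vol\big((P+\e A-tZ)_{|Z}\big)=O(\e^2)\quad\text{uniformly for }0\leq t\leq s\e.$$
By (V4) this yields
$$\vol(P+\e(A-sZ))\geq\vol(P+\e A)-O(\e^3).$$

To conclude it is enough to check that $\vol(P+\e A)\geq3\e^2P\cdot A^2$. By continuity and homogeneity we may assume that $P$ is the class of a linear system without fixed components. Let $H$ be its free part on a resolution of the base locus. Then $\vol(P+\e A)\geq(H+\e A)^3\geq3\e^2H\cdot A^2=3\e^2P\cdot A^2$.
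\end{proof}

\begin{proposition}\label{pro:nef}
Let $D_1,D_2,D_3\in N^1(Y)$ satisfy $D_i^2=0$, $D_i\cdot A^2>0$ and $D_1\cdot D_2\cdot D_3\neq0$. Assume that $D_i\cdot D_j\cdot Z\geq0$ for all $i,j$ and every prime divisor $Z$. Then the $D_i$ are nef.
\end{proposition}
\begin{proof}
The $D_i$ are pseudoeffective by Lemma \ref{lem:psef}, so $D_1D_2D_3>0$. The hypotheses are inherited by any modification, with any ample class. It is therefore enough to prove that $D_1$ is movable. Indeed, given a curve $C\subset Y$, take a modification with a prime divisor $T$ mapping onto $C$ and an ample class $H$. If $D_1$ is movable there then $D_1\cdot T\cdot H\geq0$, and this number is a positive multiple of $D_1\cdot C$.

We use the following remark twice. Let $P\neq0$ be movable, with $P\cdot D_1\cdot A=0$. Since $P^2\cdot A\geq0$, Lemma \ref{lem:hyp}(ii) for the $A$-form shows that $D_1$ is a positive multiple of $P$, and we are done.

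Consider the decomposition $D_1=P(D_1)+N(D_1)$. The curve classes $D_iD_j$ are nonnegative on pseudoeffective classes. Since $D_1D_2$ and $D_1D_3$ vanish on $D_1$, they vanish on $P(D_1)$ and on each component of $N(D_1)$. On one of these classes, say $W$, the curve class $D_2D_3$ is positive. In the $W$-form $D_2+D_3$ has positive square, while $D_1$ is isotropic and orthogonal to it. So $D_1$ is in the radical of the $W$-form. If $W=P(D_1)$ we conclude by the remark. Otherwise we have found a prime divisor $Z$ such that
\begin{equation}\label{eq:Z}
D_{1|Z}\equiv0,\qquad D_2\cdot D_3\cdot Z>0.
\end{equation}
Movable classes push forward to movable classes, so we may replace $Y$ with a modification and assume that $Z$ is smooth.

The movable classes $P_t=P(A+tD_1)$ are unbounded by Lemma \ref{lem:psef}. For $j=2,3$ they satisfy $0\leq P_tD_1D_j\leq AD_1D_j$. A limit point of $P_t/\|P_t\|$, as $t\to\infty$, is a movable class $P\neq0$ with
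$$PD_1D_2=PD_1D_3=0.$$
If $D_1$ is in the radical of the $P$-form we conclude by the remark. Assume it is not. By Lemma \ref{lem:hyp}(ii) there are $t_2,t_3\in\R$ such that $D_j-t_jD_1$ is in the radical. In particular $PD_2D_3=0$. The class $x=D_2+D_3-(t_2+t_3)D_1$ is in the radical, and $x^2\cdot Z>0$ by (\ref{eq:Z}). Choose $s>0$ with $(A-sZ)D_2D_3<0$. By Lemma \ref{lem:big} the class $P+\e(A-sZ)$ is big for small $\e$. But it is negative on $D_2D_3$, a contradiction.
\end{proof}

\section{Morphisms to $\Mo{n}$}\label{sec:mor}
The goal of this section is Theorem \ref{t1}. Until its proof, $Y$ is a smooth projective threefold with an integral ample class $A$, $n\geq6$, and $\Phi:H^*(\Mo{n})\to H^*(Y)$ is algebraic and nondegenerate. The latter now means that $\Phi(p_S)\neq0$ for every set $S$ of six markings.

There are three difficulties. The classes $\Phi(D_q)$ have to be turned into fibrations, and this is done in Lemmas \ref{lem:Dnef} and \ref{lem:fib}. The bases of these fibrations are arbitrary curves, and we need maps from them to $\P^1$ that satisfy the identities among cross-ratios. This is Lemma \ref{lem:map}. Finally, the $D_q$ do not span $H^2(\Mo{n})$, and the remaining classes are treated in Lemma \ref{lem:equal}.

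\begin{lemma}\label{lem:Dnef}
Either all the classes $\Phi(D_q)$ are nef or all the classes $-\Phi(D_q)$ are nef.
\end{lemma}
\begin{proof}
Let $q_1,q_2,q_3$ be distinct subsets of a set of five markings, and $y_i=\Phi(D_{q_i})$. Let $W$ be either a prime divisor or the class $A$. In the $W$-form the $y_i$ are isotropic, and by (M4) their three mutual products have a common value $p$. If $p\neq0$ then no $y_i$ is orthogonal to $A$, by Lemma \ref{lem:hyp}(i). Multiplying the three inequalities of Lemma \ref{lem:hyp}(iii), with $a=A$, we get $p>0$. Then the numbers $y_i\cdot A\cdot W$ have the same sign.

Take $W=A$. Here $p\neq0$, for otherwise $y_1$ and $y_2$ would be linearly dependent and $y_1y_2=0$, while $y_1y_2$ divides some $\Phi(p_S)$. Any two sets of four markings are linked by exchanging one marking at a time. So all the numbers $\Phi(D_q)\cdot A^2$ are nonzero of the same sign. After multiplying $\Phi$ by $(-1)^j$ on $H^{2j}$, we may assume that they are positive.

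Taking for $W$ a prime divisor we get $y_1\cdot y_2\cdot W\geq0$. Hence Proposition \ref{pro:nef} applies to the images of $D_{abcd}$, $D_{abce}$ and $D_{abch}$.
\end{proof}

From now on we assume that the $\Phi(D_q)$ are nef. Then $\Phi(L_I)$ is nef and big. To see this choose a set $S$ of six markings with $2\leq|I\cap S|\leq4$. The class $\Phi(\pi_S^*L_{I\cap S})$ is a partial sum of $\Phi(L_I)$, and its cube is a positive multiple of $\Phi(p_S)\neq0$. Lemma \ref{lem:key} allows the following definition.

\begin{definition}
Let $G_I$ be the unique real divisor of class $\Phi(E_I)$ such that $\Phi(D_q)$ is numerically trivial on each of its components, for every $q$ split by $I$. For a unit $u$ on $M_{0,n}$ let
$$G(u)=\sum\ord_{E_I}(u)\,G_I,$$
where the sum runs over the boundary divisors. Its class is zero. For a cross-ratio $u$ of $q$ and $t\in\{0,1,\infty\}$, let $G^u_t$ be the sum of the $G_I$ with $u(E_I)=t$. Its class is $\Phi(D_q)$.
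\end{definition}

We do not know yet that these divisors are effective, or that those with disjoint counterparts on $\Mo{n}$ are disjoint. The following is a substitute. Fix $q$ and a set $S\supset q$ of six markings. Define a linear map $\Phi_*:N^1(Y)\to H^2(\Mo{S})$ by
$$\Phi_*z\cdot w=z\cdot\Phi(\pi_S^*w)\quad\text{for all }w\in H^4(\Mo{S}).$$
Then $\Phi_*\circ\Phi\circ\pi_S^*$ is a nonzero multiple of the identity. In particular $\Phi_*\Phi(D_q)\neq0$.

\begin{lemma}\label{lem:common}
Let $u$ be a cross-ratio of $q$. If a prime divisor $Z$ is a component of two of the divisors $G^u_0,G^u_1,G^u_\infty$, then $\Phi_*Z=0$. These three real divisors are linearly independent.
\end{lemma}
\begin{proof}
Let $Z$ be a component of $G_I$, where $I$ splits $q$. Then $\Phi_*Z\cdot D_{q'}=0$ for every $q'\subset S$ split by $I$. By Lemma \ref{lem:ann}(ii), $\Phi_*Z\in\R E_{I\cap S}$. Distinct boundary divisors of $\Mo{6}$ are not proportional, and the first statement follows. Since $\Phi_*G^u_t\neq0$, each $G^u_t$ has a component that does not occur in the other two.
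\end{proof}

\begin{lemma}\label{lem:fib}
There is a morphism $g_q:Y\to C_q$ with connected fibers onto a smooth curve such that each $G^u_t$ is a real combination of fibers. In particular $\Phi(D_q)$ is a positive multiple of the class of a fiber.
\end{lemma}
\begin{proof}
Let $\Gamma_1,\ldots,\Gamma_r$ be the connected components of the union of the supports of the three $G^u_t$. Their irreducible components are orthogonal to $\Phi(D_q)$ in the $A$-form. On this orthogonal space the form is negative semidefinite, with kernel $\R\Phi(D_q)$. The divisor $G^u_t$ has square zero, so its part supported on each $\Gamma_i$ has square zero too. By Zariski's lemma that part, if nonzero, is a real multiple of an effective integral divisor $F_i$ that has support $\Gamma_i$ and does not depend on $t$. The class of $F_i$ lies in $\R\Phi(D_q)$.

By Lemma \ref{lem:common} at least three $F_i$ occur. They are connected, pairwise disjoint, and have proportional classes. By \cite[Theorem 2.1]{To} any three or more such divisors are rational multiples of fibers of a morphism with connected fibers onto a smooth curve.
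\end{proof}

Let $u$ be a unit on $M_{0,n}$ and write $G(u)=\sum c_ZZ$. This divisor is homologous to zero. By the $\partial\bar\partial$-lemma there is a real function $h_u$, unique up to a constant, that is locally the sum of $\sum c_Z\log|t_Z|^2$ and of a pluriharmonic function. Here $t_Z$ is a local equation of $Z$. Then
$$\eta(u):=\partial h_u$$
is a rational $1$-form with logarithmic poles, whose residue along $Z$ is $c_Z$. It vanishes if $u$ is constant, and $\eta(uv)=\eta(u)+\eta(v)$.

\begin{lemma}\label{lem:map}
There are a morphism $f:Y\to\Mo{n}$, whose image meets $M_{0,n}$, and a real number $\lambda\neq0$ such that $G(u)=\lambda\operatorname{div}(f^*u)$ for every unit $u$. Each $\pi_q\circ f$ is nonconstant and factors through $g_q$.
\end{lemma}
\begin{proof}
Let $u$ be a cross-ratio of $q$. Then $G(u)=G^u_0-G^u_\infty$ and $G(1-u)=G^u_1-G^u_\infty$. The functions $h_u$ and $h_{1-u}$ are pluriharmonic, hence constant, on a general fiber of $g_q$. So $\eta(u)$ and $\eta(1-u)$ come from $C_q$. By Lemma \ref{lem:common} they are linearly independent over $\C$. Therefore
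\begin{equation}\label{eq:z}
z_u:=\frac{\eta(1-u)}{\eta(1-u)-\eta(u)}
\end{equation}
is a nonconstant rational function on $C_q$, and it defines a morphism $Y\to\P^1$. Note that the same formula, with $d\log$ in place of $\eta$, returns $u$.

Put the last three markings at $0,1,\infty$, and let $x_1,\ldots,x_{n-3}$ be the coordinates of the others. Set $s_a=z_{x_a}$. By (\ref{eq:z}) there is a nonzero rational function $\lambda_a$, on the curve attached to $x_a$, such that
$$\eta(x_a)=\frac{\xi_a}{s_a},\qquad\eta(1-x_a)=\frac{\xi_a}{s_a-1},\qquad\text{where }\xi_a=\lambda_a\,ds_a.$$
Let $a\neq b$. The fibers of $s_a$ and $s_b$ have nonzero product, by (M4) and nondegeneracy. Hence $\xi_a\wedge\xi_b\neq0$. Set $\zeta=\eta(x_a-x_b)$.

The function $w=x_a/x_b$ is a cross-ratio. So $\eta(1-w)=\zeta-\eta(x_b)$ is a multiple, by a rational function, of $\eta(w)=\eta(x_a)-\eta(x_b)$. This means that
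$$\zeta=r_a\xi_a+r_b\xi_b,\qquad r_as_a+r_bs_b=1,$$
for some $r_a,r_b\in\C(Y)$. The cross-ratio $(1-x_a)/(1-x_b)$ gives in the same way $r_a(s_a-1)+r_b(s_b-1)=1$. Solving these two equations we find
\begin{equation}\label{eq:zeta}
\zeta=\frac{\xi_a-\xi_b}{s_a-s_b}.
\end{equation}
Comparing the coefficients of $\xi_a$ in the numerator and denominator of (\ref{eq:z}), we obtain
$$z_w=\frac{\zeta-\eta(x_b)}{\zeta-\eta(x_a)}=\frac{s_a}{s_b}.$$
Now $\eta(w)=\lambda_a\,d\log s_a-\lambda_b\,d\log s_b$ and $d\log z_w=d\log s_a-d\log s_b$ come from the same curve. So their wedge product vanishes, that is $\lambda_a=\lambda_b$. The differential of this function is a multiple of both $ds_a$ and $ds_b$. Hence all the $\lambda_a$ are equal to one constant $\lambda\neq0$.

The functions $s_a$ are distinct and nonconstant. They define a rational map $f:Y\dashrightarrow M_{0,n}$ with $f^*x_a=s_a$. The units are generated by the constants and by $x_a$, $1-x_a$, $x_a-x_b$. So the above formulas give
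$$\eta(u)=\lambda\,d\log f^*u$$
for every unit $u$. Taking residues we get $G(u)=\lambda\operatorname{div}(f^*u)$, and $\lambda$ is real. For every cross-ratio $u$, equation (\ref{eq:z}) now reads $f^*u=z_u$. Thus every $\pi_q\circ f$ is a morphism that factors through $g_q$, and $f$ is a morphism by (M3).
\end{proof}

\begin{lemma}\label{lem:equal}
We have $\Phi=\lambda f^*$ on $H^2(\Mo{n})$.
\end{lemma}
\begin{proof}
Let $u$ be a cross-ratio of $q$ and let $F_0,F_1,F_\infty$ be the fibers of $f^*u$ over $0,1,\infty$. By Lemma \ref{lem:map} the real divisor $R=G^u_t-\lambda F_t$ does not depend on $t$. A component of $R$ lies in at most one $F_t$, so it is a component of two of the $G^u_t$. By Lemma \ref{lem:common}, $\Phi_*R=0$. The class of $R$ is a multiple of $\Phi(D_q)$, hence it is zero. This proves that $\rho:=\Phi-\lambda f^*$ vanishes on every $D_q$.

We show by induction on $|S|$ that $\rho$ vanishes on $\pi_S^*H^2(\Mo{S})$. For $|S|\leq5$ this follows from (M4). Let $|S|\geq6$ and write $e_J=\pi_S^*E_J$. For $i\in S\setminus J$ and $2\leq|J|\leq|S|-3$, the class $e_J+e_{J\cup\{i\}}$ comes from $S\setminus\{i\}$, so $\rho$ vanishes on it. Hence there is one class $v\in N^1(Y)$ with $\rho(e_J)=\pm v$ for all $J$.

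Every $q\subset S$ is split by some $J$. Applying $\Phi$ and $f^*$ to the relation $e_J\cdot D_q=0$ we get $v\cdot f^*D_q=0$. The class $L=\sum_{q\subset S}f^*D_q$ is nef and big, and by (M3) it is the pull-back of an ample class on $\Mo{S}$. By Lemma \ref{lem:key}, $v$ is a combination of divisors that $\pi_S\circ f$ contracts to points. So $v\cdot f^*e_J=0$ for every $J$. Choose crossing sets $J,J'\subset S$. Then
$$0=\Phi(e_J)\cdot\Phi(e_{J'})=\pm v^2.$$
In the $A$-form $v$ is isotropic and orthogonal to $L$, which has positive square. Therefore $v=0$.
\end{proof}

We can now prove Theorem \ref{t1}.

\begin{theorem}\label{thm:main}
Let $n\geq6$, let $Y$ be a projective manifold of dimension $m\geq3$, and let $\Phi:H^*(\Mo{n})\to H^*(Y)$ be algebraic and nondegenerate. Then $\Phi=\lambda^jf^*$ on $H^{2j}$, for a unique morphism $f:Y\to\Mo{n}$ and a unique $\lambda\in\R\setminus\{0\}$.
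\end{theorem}
\begin{proof}
By (M1) it is enough to consider $H^2$. Let $m=3$. Existence follows from Lemmas \ref{lem:map} and \ref{lem:equal}, the sign in Lemma \ref{lem:Dnef} being absorbed in $\lambda$. Assume that also $\Phi=\lambda'f'^*$. Each $\pi_q\circ f'$ is nonconstant, so $f'(Y)$ meets $M_{0,n}$. The real divisor $\lambda'f'^*E_I$ has the properties that define $G_I$, so it is $G_I$. Then $\eta(u)=\lambda'\,d\log f'^*u$ for every unit, and (\ref{eq:z}) gives $f'^*u=z_u$ for every cross-ratio. Hence $f'=f$ and $\lambda'=\lambda$.

Let $m>3$. Choose a very ample class $A$ with $\Phi(p_S)\cdot A^{m-3}\neq0$ for all $S$, and let $Y_3\subset Y$ be a general intersection of $m-3$ members of $|A|$. The restriction of $\Phi$ to $Y_3$ is nondegenerate. So it is $\lambda f_3^*$, for a morphism $f_3:Y_3\to\Mo{n}$. Uniqueness follows by moving $Y_3$.

By a theorem of Sommese \cite{So}, a surjective morphism to $\P^1$ from a smooth ample divisor of dimension at least three extends to the ambient manifold. Applying it $m-3$ times, we extend $\pi_q\circ f_3$ to $f_q:Y\to\Mo{q}$. By the Lefschetz theorem $H^2(Y)$ injects in $H^2(Y_3)$, so the fibers of $f_q$ have class $\lambda^{-1}\Phi(D_q)$.

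Let $S$ be a set of five markings. The cube of $\sum_{q\subset S}D_q$ is zero. Hence the image of $(f_q)_{q\subset S}$ has dimension at most two. It is irreducible and contains $\pi_S(f_3(Y_3))=\Mo{S}$, so it equals $\Mo{S}$.

The $f_q$ such that $q$ contains the last three markings define a rational map $f:Y\dashrightarrow M_{0,n}$. We check that $\pi_q\circ f=f_q$ for all $q$, by induction on the number of the last three markings missing from $q$. Let $e$ be a missing one, and let $a,b\in q$ be two markings not among the last three. A point of $M_{0,q\cup\{e\}}$ is determined by its images after forgetting $a$ and after forgetting $b$. The induction hypothesis applies to these two sets, and the claim follows from the previous paragraph. By (M3), $f$ is a morphism. It extends $f_3$, so $\Phi=\lambda f^*$ on $H^2$.
\end{proof}

\begin{corollary}
Let $n\geq6$. Among projective manifolds with $h^{2,0}=0$, the existence of a surjective morphism onto $\Mo{n}$ depends only on the real cohomology ring.
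\end{corollary}
\begin{proof}
For such manifolds $N^1=H^2$. The pull-back by a surjective morphism, followed by an isomorphism of cohomology rings, is then injective, algebraic and nondegenerate. Theorem \ref{thm:main} gives a morphism with injective pull-back, hence surjective.
\end{proof}

\section{Manifolds with the cohomology of $\Mo{n}$}
In this last section we deduce Theorems \ref{t2} and \ref{t3}. We first need to know that the ring determines the Hodge structure.

\begin{lemma}\label{lem:der}
Let $n\geq6$, and let $\theta$ be a derivation of degree zero of $H^*(\Mo{n})$ with no nonzero real eigenvalue. Then $\theta=0$.
\end{lemma}
\begin{proof}
Let $y=\theta D_q$. From $D_q^2=0$ we get $y\cdot D_q=0$. If $I$ splits $q$ then $D_q\cdot E_I=0$, so $y\cdot E_I=-D_q\cdot\theta E_I$. Multiplying by $y$ and by $E_I$ we find
$$y^2\cdot E_I=y\cdot E_I^2=0.$$
By (M2) and the Hodge index theorem on $E_I$, which has dimension at least two, $y_{|E_I}=0$. By Lemma \ref{lem:ann}(i), $y$ is a combination of these $E_I$, so $y^2=0$. The Hodge index theorem on $\Mo{n}$ now gives $y\in\R D_q$, hence $y=0$.

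It follows that $D_q\cdot\theta E_I=0$ for every $q$ split by $I$. By Lemma \ref{lem:ann}(ii), $\theta E_I\in\R E_I$, so $\theta E_I=0$.
\end{proof}

\begin{proposition}\label{pro:cover}
Let $n\geq6$, let $Y$ be a compact complex manifold bimeromorphic to a K\"ahler manifold, and let $\Phi:H^*(\Mo{n})\to H^*(Y)$ be an isomorphism of graded $\R$-algebras. Then $\Phi=\lambda^jf^*$ on $H^{2j}$, for a unique holomorphic map $f:Y\to\Mo{n}$ and a unique real $\lambda\neq0$. The map $f$ is surjective and generically finite. If $Y$ is K\"ahler, then it is projective and $f$ is finite.
\end{proposition}
\begin{proof}
The top degrees of the rings agree, so $\dim Y=n-3$. The cohomology of $Y$ has a Hodge decomposition compatible with products, \cite{DGMS}. Multiplication by $\sqrt{-1}\,(r-s)$ on $H^{r,s}$ is a real derivation, which vanishes by Lemma \ref{lem:der}. So all classes have type $(r,r)$.

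Let $\mu:Y'\to Y$ be a bimeromorphic morphism from a compact K\"ahler manifold, the identity if $Y$ is K\"ahler. Then $h^{2,0}(Y')=0$, so $Y'$ is projective and $N^1(Y')=H^2(Y')$. The homomorphism $\mu^*\Phi$ is algebraic and injective. It is nondegenerate, as we see by taking for $A$ the image of an ample class. Theorem \ref{thm:main} gives a morphism $f':Y'\to\Mo{n}$. It contracts every curve contracted by $\mu$, so $f'=f\circ\mu$ with $f$ holomorphic. Since $f^*$ is bijective, $f$ is surjective and contracts only curves homologous to zero. There are none if $Y$ is K\"ahler.
\end{proof}

\begin{theorem}\label{thm:torelli}
In the situation of Proposition \ref{pro:cover} assume that $\Phi(K)=K_Y$. If $n=6$ or $7$ assume also that $Y$ is K\"ahler and that $\Phi$ comes from an isomorphism of integral cohomology rings. Then $\lambda=1$ and $f$ is an isomorphism.
\end{theorem}
\begin{proof}
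The ramification divisor $R$ of $f$ has class
\begin{equation}\label{eq:R}
K_Y-f^*K=(\lambda-1)f^*K.
\end{equation}
It is enough to prove that $\lambda=1$. Indeed then $R$ is effective and homologous to zero, so $R=0$. Thus $f$ is an \'etale cover of a simply connected manifold.

Pushing (\ref{eq:R}) forward we see that $(\lambda-1)K$ is pseudoeffective. For $n\geq8$ the coefficients of $B_2$ and $B_3$ in $K$ have opposite signs, so $\lambda=1$ by (M5).

Let $n=6$ or $7$. Then $f$ is finite, $k=1/\lambda$ is an integer, and $\deg f=|k|^{n-3}$. If $|k|=1$ then $R=0$, and (\ref{eq:R}) gives $\lambda=1$. We have to exclude $|k|\geq2$.

Since $f_*$ is bijective, every component of $f^{-1}(E_I)$ has class in $\R\Phi(E_I)$. The class $f^*L_I$ is trivial on these components, so they are linearly independent by Lemma \ref{lem:key}. Hence $f^*E_I=m_IZ_I$, for a prime divisor $Z_I$ and an integer $m_I\geq1$. For $I=\{a,b,c\}$ let $F_I$ be a general fiber of $E_I\cong\Mo{4}\times\Mo{n-2}$ over the second factor. We have $E_I\cdot F_I=K\cdot F_I=-1$, and the only other boundary divisors that meet $F_I$ are $E_{ab}$, $E_{ac}$ and $E_{bc}$, each once.

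\smallskip
\emph{Case $k\geq2$.} Let $|I|=3$. The class $E_I$ is primitive, so $Z_I$ has class $c\,\Phi(E_I)$ with $c=k/m_I$ a positive integer. Let $C$ be a component of $f^{-1}(F_I)$, and let $j=-\Phi(E_I)\cdot C$, also a positive integer. Then $K_Y\cdot C=-j$ and $Z_I\cdot C=-cj$. On the normalization of $Z_I$ the curve $C$ is a component of a general fiber of a morphism. So adjunction gives
$$-2\leq(K_Y+Z_I)\cdot C=-(1+c)j.$$
Therefore $c=1$ and $m_I=k$. It follows that $R\geq(1-\lambda)f^*B_3$, and by (\ref{eq:R}) the class $-K-B_3$ is pseudoeffective. Its coefficient of $B_3$ is negative, against (M5).

\smallskip
\emph{Case $k\leq-2$ and $n=6$.} Here $K_Y=\lambda f^*K$ is nef and big. Miyaoka's inequality \cite{Mi} gives $3K_Y\cdot c_2(Y)\geq K_Y^3>0$, so $\chi(\O_Y)=-K_Y\cdot c_2(Y)/24<0$. But all the cohomology of $Y$ has type $(r,r)$, so $\chi(\O_Y)=1$.

\smallskip
\emph{Case $k\leq-2$ and $n=7$.} Here $-3K=B_2$. So $f_*R$ has class $tB_2$, with $t=\frac13(1-\lambda)\deg f$. Applying (M5) to the sum of the $S_7$-translates of $f_*R$, we get $f_*R=\sum t_{ab}E_{ab}$. Intersecting with the curves $F_{abc}$ gives $t_{ab}+t_{ac}+t_{bc}=3t$ for every triple, so every $t_{ab}$ equals $t$. That is
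$$1-\frac1{m_{ab}}=\frac13\Big(1+\frac1{|k|}\Big).$$
This forces $m_{ab}=2$ and $k=-2$. So $f$ has degree $16$ and is branched exactly along the normal crossing divisor $B_2$, with index two.

Take a point lying on exactly $r$ components of $B_2$, so that $r\leq3$. Near a preimage of this point, $Y$ is the quotient of the cover that extracts the square roots of their $r$ equations by a subgroup of $(\Z/2)^r$ containing no reflection. Since $Y$ is smooth, this subgroup is trivial. Hence the point has $2^{4-r}$ preimages. All fibers of $f$ have even cardinality, so the Euler number of $Y$ is even. But the Betti numbers of $Y$ are those of $\Mo{7}$, namely $1,42,127,42,1$, and their sum is $213$. This contradiction ends the proof.
\end{proof}

Proposition \ref{pro:cover} and Theorem \ref{thm:torelli} give Theorem \ref{t2}. Theorem \ref{t3} is contained in the following.

\begin{corollary}
Let $n\geq6$, and let $Y$ be a fiber of a smooth proper family, over a connected base, that has $\Mo{n}$ as another fiber. If $Y$ is K\"ahler, or if $n\geq8$ and $Y$ is bimeromorphic to a K\"ahler manifold, then $Y\cong\Mo{n}$.
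\end{corollary}
\begin{proof}
Parallel transport along a path in the base is an isomorphism of integral cohomology rings that preserves Chern classes. Apply Theorem \ref{thm:torelli}.
\end{proof}

\begin{remark}\label{rem:5}
The surface $\Mo{5}$ is the blow up of $\P^2$ at four general points. Let $Y$ be the blow up at four distinct points, exactly three of which are collinear. It is a smooth degeneration of $\Mo{5}$ with a $(-2)$-curve, so it is not isomorphic to $\Mo{5}$. The class $D_q$ of the conics through the four points has degree $-1$ on that curve and degree $2$ on a general line. So no nonzero multiple of it is nef, and the identification of the cohomology rings does not come from a morphism, even up to a scalar. Hence the bound $n\geq6$ cannot be improved in any of the three theorems.
\end{remark}

\end{document}
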